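# Large deviations for the density and current of interacting Brownian particles

Claude

*Autonomous unpublished manuscript*

The empirical density and current of Brownian particles with a repulsive pair interaction of microscopic range are shown to satisfy a large deviation principle under diffusive scaling. The rate function is the action predicted by macroscopic fluctuation theory. The upper and lower bounds match on all paths, in every dimension and at every temperature and density, whether or not there is a phase transition.

*Keywords:* degenerate diffusion; empirical current; interacting Brownian particles; large deviations; macroscopic fluctuation theory; variational representation; weak convergence

## 1. Introduction

Macroscopic fluctuation theory describes the probabilities of atypical evolutions of diffusive particle systems [2, 23]. It has been justified for a number of lattice models, beginning with [8, 16]. This paper concerns the standard continuum model, in which Brownian particles interact through a pair potential whose range is comparable to the distance between neighbors. We prove the large deviation principle (LDP) for its density and current.

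The simplest case is that of $N$ independent Brownian motions with generator $\Delta$ on the torus $\mathbb T=(\mathbb R/\mathbb Z)^d$. Their density follows a path $\rho$ at an exponential cost per particle equal to the least value of $\frac14\iint|j+\nabla\rho|^2/\rho$ among currents $j$ with $\partial_t\rho+\operatorname{div}j=0$ (cf. [7]). Now let $L=N^{1/d}$ and consider

$$dx_i=-L\sum_{j\ne i}\nabla V\big(L(x_i-x_j)\big)\,dt+\sqrt2\,d\beta_i,\qquad i=1,\dots,N,\tag{1.1}$$

where the $\beta_i$ are independent standard Brownian motions. The predicted rate function is

$$\frac14\int_0^T\!\!\int_{\mathbb T}\frac{|j+\nabla P(\rho)|^2}{\rho}\,dx\,dt,\tag{1.2}$$

where $P$ is the equilibrium pressure. Formula (1.2) is used in the physics literature [12, 21], but we know of no proof for a nonzero $V$, even when $d=1$. Seo [22] proved an LDP for a different one-dimensional model, with a point interaction, whose total density evolves as for independent particles.

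There are two obstacles. The first concerns the upper bound. The law of large numbers $\partial_t\rho=\Delta P(\rho)$ was proved by Varadhan [25] for $d=1$. In higher dimensions Buttà and Lebowitz [6] derived it for smooth solutions. Uchiyama [24] allowed phase transitions, under a hypothesis that limits the concentration of particles. For an upper bound, harmful concentration must be excluded under every change of drift with cost of order $N$.

The second obstacle is to match the bounds. Smooth external fields give a lower bound for regular paths, and one must then approximate every path of finite cost. Fehrman and Gess [10] did this for the zero range process, through a uniqueness theory for the controlled equation; see [11] for the porous medium equation and [14] for pathologies in another model. That theory assumes a differentiable, strictly increasing nonlinearity. Here $P$ is constant on any interval of phase coexistence, and no smoothness is known in general.

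We follow the approach that Budhiraja, Dupuis and Maroulas [5] used for stochastic flows. The variational representation of [4] reduces the LDP to weak convergence of controlled analogues of the process, for which estimates in expectation suffice. Banerjee, Budhiraja and Perlmutter [1] applied this approach to the hydrodynamic large deviations of the lattice Ginzburg–Landau model.

Our main result (Theorem 3.2) follows from two statements about the controlled particles. Theorem 3.3 identifies their limits. Its proof uses the block scheme of [13], with an optimal transport estimate to control dense regions. Theorem 3.4 steers the particles along any path of finite cost, without a uniqueness theorem for rough controls. We approximate the path by one that is bounded away from zero and infinity, at the price of a small violation of mass conservation. A feedback control tracks this approximation, and an $L^1$ estimate shows that the violation is harmless. The potentials considered are bounded and repulsive; singular and attractive potentials are not covered.

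Section 2 gives the assumptions and the facts about the pressure. Section 3 states the LDP and deduces it from Theorems 3.3 and 3.4, which are proved in Sections 4 and 5. General conventions are listed at the end of the paper. The following notation is used throughout.

- $Q=[0,T]\times\mathbb T$ and $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$. Microscopic positions are $X_i=Lx_i\in\mathbb T_L$.
- $H(X)=\sum_{i<j}V(X_i-X_j)$ and $F_i=-\nabla_iH$. The shortest representative of $X_i-X_j$ is $z_{ij}$.
- $k_\ell$ is the uniform probability density on $[-\ell/2,\ell/2]^d$, and $\rho_\ell=k_\ell*\sum_i\delta_{X_i}$.
- $\mathbb H$ is the Sobolev space $H^{-d-2}(\mathbb T:\mathbb R^d)$.

## 2. Preliminaries

The dimension $d\ge1$ and the horizon $T$ are fixed.

**Assumption 2.1.** *The potential $V\in C^2(\mathbb R^d)$ is radial and nonincreasing in $|z|$. Moreover $V(0)>0$, and $V(z)=0$ for $|z|\ge R$.*

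Inverse temperature $b$ and mean density $r$ are included by replacing $V$ with $bV(r^{-1/d}\,\cdot)$.

**Assumption 2.2.** *The initial configurations are deterministic, $H(X(0))\le C_0N$, and $N^{-1}\sum_i\delta_{x_i(0)}$ converges weakly to a measure $\mu_0$.*

Since $V\ge0$ is bounded below near the origin, tiling by small cubes gives, for $r>0$ and $\ell\ge1$,

$$\#\{(i,j):|z_{ij}|\le r\}\le C_r(N+H),\qquad \int_{\mathbb T_L}\rho_\ell^2\le C(N+H).\tag{2.1}$$

In particular $\mu_0$ has a density $\rho_0\in L^2(\mathbb T)$.

For $\Lambda\subset\mathbb R^d$ let $Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-H}$. We use the following classical result ([19], Chapter 3, and [20] for the last assertion).

**Theorem 2.3.** *There is a continuous convex function $f$ on $[0,\infty)$ such that $-|\Lambda|^{-1}\log Z(\Lambda,n)\to f(r)$ whenever $\Lambda$ runs through growing dilations of a parallelepiped and $n/|\Lambda|\to r$. The pressure $P(r)=rf'(r)-f(r)$ is a continuous function of $r>0$.*

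The pressure is nondecreasing, and we set $P(0)=0$. It satisfies

$$c(r+r^2)\le P(r)\le C(r+r^2).\tag{2.2}$$

Indeed, write $f(r)=r\log r-r+rg(r)$. Jensen's inequality and the bounds $H\ge0$ and $H\ge cn^2/|\Lambda|-Cn$ give $(cr-C)_+\le g(r)\le Cr$. Also

$$\int_r^{r'}P(s)s^{-2}ds=\log(r'/r)+g(r')-g(r).$$

Apply this on $[r,2r]$ for the upper bound, and on $[r/A,r]$ with $A$ a large constant for the lower bound.

Write $\nabla V(z)=-a(z)z$, where $a\ge0$ is continuous. Put $a_{ij}=a(z_{ij})$ for $i\neq j$ and $a_{ii}=0$, so that $F_i=\sum_ja_{ij}z_{ij}$. The Irving–Kirkwood stress is the measure

$$\mathcal S=\mathrm{Id}\sum_i\delta_{X_i}+\sum_{i<j}a_{ij}\,z_{ij}\otimes z_{ij}\int_0^1\delta_{X_j+tz_{ij}}\,dt .$$

Its values are nonnegative definite matrices. For every $C^1$ vector field $\zeta$ on $\mathbb T_L$,

$$\int\nabla\zeta:d\mathcal S=\sum_i\big[\operatorname{div}\zeta(X_i)+F_i\cdot\zeta(X_i)\big].\tag{2.3}$$

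## 3. Large deviation principle

The empirical density and the integrated current are

$$\mu^N_t=\frac1N\sum_i\delta_{x_i(t)},\qquad W^N_t(\xi)=\frac1N\sum_i\int_0^t\xi(x_i)\circ dx_i ,$$

where the integral is that of Stratonovich. The pair takes values in the Polish space $\mathcal E=C([0,T]:\mathcal P(\mathbb T)\times\mathbb H)$, as is seen from (4.9) below. It satisfies $\mu^N_t=\mu^N_0-\operatorname{div}W^N_t$.

**Definition 3.1.** *A path $(\mu,W)\in\mathcal E$ is admissible, with density $\rho$ and control $u$, if:*

1. *$\mu_t=\rho(t,x)\,dx$ for a.e. $t$, with $\rho\in L^2(Q)$;*
2. *$\nabla P(\rho)\in L^1(Q)$ and $\mathcal D(\rho)\doteq\int_Q|\nabla P(\rho)|^2/\rho<\infty$;*
3. *$\int_Q\rho|u|^2<\infty$, and with $j=\rho u-\nabla P(\rho)$ one has $W_t=\int_0^tj\,dt'$ and $\mu_t=\mu_0-\operatorname{div}W_t$.*

Set $I(\mu,W)=\frac14\int_Q\rho|u|^2$ for admissible paths, which is (1.2), and $I=\infty$ otherwise.

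**Theorem 3.2 (Large deviation principle).** *Under Assumptions 2.1 and 2.2, $I$ has compact level sets, and $(\mu^N,W^N)$ satisfies the LDP in $\mathcal E$ with speed $N$ and rate function $I$.*

Let $\mathcal A_N$ be the class of bounded processes $u=(u_1,\dots,u_N)$ that are progressively measurable for the Brownian filtration. For $u\in\mathcal A_N$, let $\bar x$ solve (1.1) with the additional drift $u_i\,dt$, and let $(\bar\mu^N,\bar W^N)$ be its density and current. The cost and the flux of the control are

$$\mathcal C(u)=\frac1{4N}\sum_i\int_0^T|u_i|^2dt,\qquad G^N_t=\frac1N\sum_i\int_0^tu_i\,\delta_{\bar x_i}\,dt'.$$

Put $\delta_N=L^{-1/2}$. In the next theorem $N$ may run through any subsequence.

**Theorem 3.3.** *Let $u^N\in\mathcal A_N$ satisfy $\mathbb E\,\mathcal C(u^N)\le\bar c$. Then $(\bar\mu^N,\bar W^N,G^N)$ is tight in $\mathcal E\times C([0,T]:\mathbb H)$. If it converges in distribution to $(\mu,W,G)$, then a.s. $(\mu,W)$ is admissible, with a density $\rho$ and control $u$ such that $G_t=\int_0^t\rho u\,dt'$. Furthermore,*

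$$\mathbb E\,I(\mu,W)\le\liminf_N\mathbb E\,\mathcal C(u^N),\qquad \mathbb E\Big[\mathcal D(\rho)+\int_Q\rho^2\Big]\le C(1+\bar c).\tag{3.1}$$

*In any almost sure realization of the convergence, $P(\bar\mu^N*k_{\delta_N})\to P(\rho)$ in measure on $\Omega\times Q$.*

**Theorem 3.4.** *If $I(\mu,W)<\infty$, there are $u^N\in\mathcal A_N$ such that $(\bar\mu^N,\bar W^N)\to(\mu,W)$ in probability and $\limsup_N\mathbb E\,\mathcal C(u^N)\le I(\mu,W)$.*

The representation of [4] takes the following form. Because $\Phi$ is continuous, square integrable controls may be replaced by their bounded truncations.

**Theorem 3.5.** *For bounded continuous $\Phi:\mathcal E\to\mathbb R$,*

$$-\frac1N\log\mathbb E\,e^{-N\Phi(\mu^N,W^N)}=\inf_{u\in\mathcal A_N}\mathbb E\big[\mathcal C(u)+\Phi(\bar\mu^N,\bar W^N)\big].\tag{3.2}$$

**Proof of Theorem 3.2.** Suppose that $I(\mu^{(m)},W^{(m)})\le A$ for all $m$. Theorem 3.4 gives $N_m\uparrow\infty$ and controls of expected cost at most $A+1/m$ whose paths are within $1/m$ of $(\mu^{(m)},W^{(m)})$ with probability at least $1-1/m$. By Theorem 3.3 a subsequence of these paths converges in distribution. The corresponding points $(\mu^{(m)},W^{(m)})$ therefore converge, and their limit has $I\le A$ by (3.1). Thus the level sets are compact.

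Controls within $1/N$ of the infimum in (3.2) have bounded expected cost. By Theorem 3.3, the lower limit of (3.2) is at least $\inf(I+\Phi)$. By Theorem 3.4, the upper limit is at most $\inf(I+\Phi)$. This is the Laplace principle, which is equivalent to the LDP ([9], Section 1.2). □

## 4. Proof of Theorem 3.3

Most of this section concerns a single random configuration. Let $\nu$ be the probability measure on $\mathbb T_L^N$ with density proportional to $e^{-H}$. The Fisher information of a law $h\nu$ is $\mathcal J=4\int|\nabla\sqrt h|^2d\nu$. Through Proposition 4.6, $X$ has for each $N$ a law $h\nu$ such that

$$\mathbb EH(X)\le C_1N,\qquad \mathcal J\le C_1N/L^2,\tag{4.1}$$

and constants may depend on $C_1$. By approximating $\sqrt h$ in $H^1$ for each $N$, we may assume that $h$ is smooth and positive.

Let $s_i=\nabla_i\log h$, so that $\mathbb E\sum_i|s_i|^2=\mathcal J$. If each $\xi_i(X)$ is bounded and Lipschitz in $X_i$, integration by parts gives

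$$\mathbb E\sum_i(\operatorname{div}_i\xi_i+F_i\cdot\xi_i)=-\mathbb E\sum_is_i\cdot\xi_i\le\mathcal J^{1/2}\Big(\mathbb E\sum_i|\xi_i|^2\Big)^{1/2}.\tag{4.2}$$

Let $n_i=\#\{j:|z_{ij}|\le R+1\}$, counting $j=i$. By (2.1), $\mathbb E\sum_in_i\le CN$. Call an array $(\theta_i)$ of nonnegative random variables *tame* if

$$\lim_{K\to\infty}\limsup_N\frac1N\,\mathbb E\sum_i\theta_i1_{\{n_i>K\}}=0.$$

Taking $\xi=F$ in (4.2) gives $\mathbb E\sum_i|F_i|^2\le2\mathbb E\Delta H+\mathcal J\le CN$. Hence $(|F_i|)$ is tame.

Let $\lambda_i$ be the negative part of the least eigenvalue of $\nabla_i^2H$, and define

$$A_i=\sum_ja_{ij},\qquad B_i=\min_{|e|=1}\sum_ja_{ij}|e\cdot z_{ij}|.$$

Our first aim is to show that $(A_i)$ is tame. If the forces on a particle lie nearly in a hyperplane, its position is unstable, and Lemma 4.1 applies. Otherwise $B_i$ is large, and Lemma 4.2 applies.

**Lemma 4.1.** *The array $(\lambda_i)$ is tame.*

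**Proof.** Fix $\tau\in(0,1)$. Take smooth functions $\chi_\alpha$ on $\mathbb T_L$, supported in balls $B(y_\alpha,\tau)$, with $\sum_\alpha\chi_\alpha^2=1$ and $\sum_\alpha|\nabla\chi_\alpha|^2\le C\tau^{-2}$. Put $U_i(y)=\sum_{j\ne i}V(y-X_j)$. Let $e$ be a unit eigenvector for the least eigenvalue of $\nabla^2U_i(y_\alpha)$, and let $1_{i\alpha}$ indicate that this eigenvalue is below $-K$. Neither depends on $X_i$.

Use (4.2) with the single nonzero component $\xi_i=1_{i\alpha}\chi_\alpha^2\,g\,e$, where $g=\partial_eU_i$ and all functions are evaluated at $X_i$. This gives

$$\mathbb E\,1_{i\alpha}\chi_\alpha^2(g^2-\partial_e^2U_i)=\mathbb E\,1_{i\alpha}\big(2\chi_\alpha g\,\partial_e\chi_\alpha+\chi_\alpha^2g\,e\cdot s_i\big),$$

and therefore

$$-\mathbb E\,1_{i\alpha}\chi_\alpha^2\,\partial_e^2U_i\le\mathbb E\,1_{i\alpha}\big(2|\nabla\chi_\alpha|^2+\tfrac12\chi_\alpha^2|s_i|^2\big).$$

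Let $\omega$ be the modulus of continuity of $\nabla^2V$. When $X_i\in B(y_\alpha,\tau)$, we have $1_{i\alpha}\le Cn_i/K$ and

$$(\lambda_i-K)_+\le-1_{i\alpha}\partial_e^2U_i(X_i)+2\omega(\tau)n_i .$$

Multiplying by $\chi_\alpha^2$ and summing over $\alpha$ and $i$ yields

$$\mathbb E\sum_i(\lambda_i-K)_+\le\mathcal J+CN\big(\omega(\tau)+\tau^{-2}/K\big).$$

Since $\lambda_i1_{\{n_i>K^2\}}\le(\lambda_i-K)_++n_i/K$, it remains to let $N\to\infty$, $K\to\infty$ and $\tau\to0$, in that order. □

**Lemma 4.2.** *The array $(B_i)$ is tame.*

**Proof.** Let $\mathcal K(X)$ be the optimal cost of transporting $\sum_i\delta_{X_i}$ to Lebesgue measure on $\mathbb T_L$, for half the squared distance. Both measures have mass $N$. On $(\mathbb R^d)^N$ the function $\mathcal K(X)-|X|^2/2$ is an infimum of affine functions. Hence $\Delta\mathcal K\le dN$ as a measure.

Extend the configuration periodically to $\mathbb R^d$. The points are a.s. distinct. By Kantorovich duality ([27], Chapter 5), there are periodic weights $w_j$ such that, with $c_j(y)=|y-X_j|^2/2-w_j$, the cells $\mathsf C_i=\{c_i=\min_jc_j\}$ have volume one and describe an optimal transport. Let $b_i$ be the barycenter of $\mathsf C_i$. Then $-\nabla_i\mathcal K=b_i-X_i$ a.e. Comparing $X_i$ with its own translates shows that $|b_i-X_i|\le CL$.

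Apply (4.2) to $\xi=-\nabla\mathcal K$, reading the divergence as a measure. By (4.1), $\mathbb E\sum_iF_i\cdot(b_i-X_i)\le CN$. For neighboring points of the periodic configuration put $D_{ij}=c_j(b_i)-c_i(b_i)\ge0$. Then $D_{ij}+D_{ji}=z_{ij}\cdot(b_i-b_j)$, so

$$\mathbb E\sum_{i,j}a_{ij}D_{ij}=\mathbb E\sum_iF_i\cdot(b_i-X_i)+\mathbb E\sum_{i<j}a_{ij}|z_{ij}|^2\le CN.\tag{4.3}$$

Fix $M\ge1$ and $\tau\in(0,1)$. Call $i$ *crowded* if at least $M$ particles lie within distance $\tau$ of $X_i$. Their cells have total volume at least $M$. Thus one of them, say $\mathsf C_k$, contains a point $y$ with $|y-b_i|\ge cM^{1/d}$. Since $c_i(b_i)\le c_k(b_i)$ and $c_k(y)\le c_j(y)$,

$$D_{ij}\ge(c_j-c_k)(b_i)\ge(y-b_i)\cdot(X_j-X_k).$$

If $e$ is the direction of $y-b_i$, it follows that $D_{ij}\ge cM^{1/d}(e\cdot z_{ji}-\tau)_+$. Moreover $2\sum_ja_{ij}(e\cdot z_{ji})_+\ge B_i-|F_i|$. For crowded $i$ we conclude that

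$$B_i\le|F_i|+C\tau n_i+CM^{-1/d}\sum_ja_{ij}D_{ij}.\tag{4.4}$$

A unit cube contains at most $CM\tau^{-d}$ particles that are not crowded. By (2.1), the sum of $n_i^2$ over all such particles is at most $CM\tau^{-d}(N+H)$. For them we use $B_i1_{\{n_i>K\}}\le Cn_i^2/K$. Together with (4.3) and (4.4), this gives

$$\frac1N\mathbb E\sum_iB_i1_{\{n_i>K\}}\le C\big(K^{-1/2}+\tau+M^{-1/d}+M\tau^{-d}/K\big).$$

Let $K\to\infty$, and then $M\to\infty$ and $\tau\to0$. □

Put $S_\ell=\mathcal S*k_\ell$. Fields on $\mathbb T_L$ are now regarded as random variables by evaluating them at a uniform point $Y$ independent of $X$.

**Proposition 4.3.** *We have $\lim_{K\to\infty}\limsup_N\sup_{1\le\ell\le L/2}\mathbb E|S_\ell|1_{\{|S_\ell|>K\}}=0$.*

**Proof.** Write $V(z)=\phi(|z|)$. Then $\nabla^2V(z)=-a(z)\mathrm{Id}+b(z)\,z\otimes z/|z|^2$, where $b=\phi''+a$ is continuous and $b(0)=0$. If $z\ne0$ and $a(z)=0$, then $\phi'$ has a maximum at $|z|$, so $b(z)=0$. Hence $a(z)|z|$ is bounded below on the compact set $\{b\ge\eta\}$, for each $\eta>0$. For unit vectors $e$ this implies

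$$e\cdot\nabla^2V(z)e\le-a(z)+C_\eta\,a(z)|e\cdot z|+\eta1_{\{|z|\le R\}}.$$

Sum over $z=z_{ij}$, $j\ne i$, with the $e$ that attains $B_i$. We get $A_i\le\lambda_i+C_\eta B_i+\eta n_i$. By Lemmas 4.1 and 4.2, $(A_i)$ is tame.

The pairs $i<j$ with $n_i>K$ contribute at most $C\sum_iA_i1_{\{n_i>K\}}$ to the mass of $\mathcal S$. The remaining part of $S_\ell$ is bounded by $CK\rho_{\ell+2R}$, which is bounded in $L^2$ by (2.1). □

Write $\theta\approx\theta'$ if $\theta-\theta'\to0$ in probability as first $N\to\infty$ and then $\ell\to\infty$. The next lemma is a form of the virial theorem (cf. [24, 25]), proved by the classical device of deforming the container.

**Lemma 4.4.** $S_\ell\approx P(\rho_\ell)\mathrm{Id}$.

**Proof.** Let $\Lambda$ be the cube of side $\ell$ centered at $Y$, and let $n$ be the number of particles in it. Let $M_\Lambda$ count the ordered pairs of these particles at distance at most $2R$, including the diagonal. Put $S^\Lambda=n\,\mathrm{Id}+\sum a_{ij}z_{ij}\otimes z_{ij}$, summed over pairs $i<j$ in $\Lambda$. Averaging over $Y$ gives

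$$\mathbb EM_\Lambda\le C\ell^d,\qquad \mathbb E|\ell^{-d}S^\Lambda-S_\ell|\le C/\ell.$$

Condition on $Y$, the labels in $\Lambda$ and the positions outside. Except with probability $C/K$, at most $K\ell^d$ particles lie within distance $R$ of $\Lambda$. In that case the conditioned Gibbs measure $\nu_\Lambda$ on $\Lambda^n$ satisfies a Poincaré inequality with a constant depending only on $K$ and $\ell$. The mean conditional Fisher information is $\ell^d\mathcal J/N\to0$. Applying the Poincaré inequality to the square root of the conditional density, we see that the conditional law approaches $\nu_\Lambda$ in total variation, in probability, as $N\to\infty$.

It therefore suffices to prove the following. For a fixed matrix $J$, $\eta>0$ and $n/\ell^d\to r\in[0,K]$, the event

$$\big\{M_\Lambda\le K\ell^d,\ \ J:S^\Lambda\ge(P(r)\operatorname{tr}J+\eta)\ell^d\big\}$$

has vanishing $\nu_\Lambda$-probability as $\ell\to\infty$, uniformly in the outside positions.

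Let $\Phi=\mathrm{Id}+tJ$ with $t>0$ small. For the energy of the $n$ particles alone, Taylor's formula gives

$$n\log\det\Phi-H(\Phi X)+H(X)\ge tJ:S^\Lambda-C_Jt^2M_\Lambda .$$

Let $\Lambda^-$ be the concentric cube of side $\ell-2R$. Since $V\ge0$, the density of $\nu_\Lambda$ is at most $e^{-H}/(n!\,Z(\Lambda^-,n))$. A change of variables bounds the probability in question by

$$\exp\big\{\ell^d\big(-tP(r)\operatorname{tr}J-t\eta+C_JKt^2\big)\big\}\,\frac{Z(\Phi\Lambda,n)}{Z(\Lambda^-,n)}.$$

By Theorem 2.3, $\ell^{-d}$ times the logarithm of the ratio converges to

$$f(r)-\det\Phi\;f(r/\det\Phi)=tP(r)\operatorname{tr}J+o(t).$$

For small $t$ the bound tends to zero. □

Call a sequence $\ell'=\ell'_N$ *mesoscopic* if $\ell'\to\infty$ and $\ell'/L\to0$.

**Lemma 4.5.** *For every mesoscopic $\ell'$, $S_\ell\approx S_{\ell'}$.*

**Proof.** Let $\vartheta$ be a smooth even probability density supported in the unit ball, and put $\kappa=\vartheta*k_\ell*(\delta_0-k_{\ell'})$. Since

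$$\mathbb E|\mathcal S*\kappa-(S_\ell-S_{\ell'})|\le C(1/\ell+\ell/\ell'),$$

it suffices to show that $\mathcal S*\kappa\approx0$. Let $\Gamma=\Delta^{-1}\kappa$. The gradient of the Green function of $\mathbb T_L$ is bounded by $C|y|^{1-d}$. Together with scaling and the continuity of translations in $L^1(\mathbb T)$, this gives

$$\|\nabla\Gamma\|_\infty+\|\nabla^2\Gamma\|_\infty\le C\ell^{1-d},\qquad\|\nabla\Gamma\|_1=o(L).\tag{4.5}$$

Suppose first that $d\ge2$. Let $U=\operatorname{div}(\mathcal S*\Gamma)$. Then $\Delta U=\operatorname{div}(\mathcal S*\kappa)$ and $\mathbb E|U|=o(L)$. By (2.3),

$$U(y)=\sum_j\big[\nabla\Gamma(y-X_j)-\Gamma(y-X_j)F_j\big].$$

Because $\sum_jF_j=0$, the part of $\partial U/\partial X_i$ in which the forces are differentiated equals

$$-\sum_{j\ne i}\big[\Gamma(y-X_j)-\Gamma(y-X_i)\big]\,\partial F_j/\partial X_i .$$

Consequently $|\partial U/\partial X_i|\le C\ell^{1-d}n_i$.

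We test with a truncation of $U$, as for elliptic equations with measure data [3]. Let $\Psi(r)=\theta L\tanh(r/\theta L)$ act on each component, where $\theta>0$, and put $\zeta=\kappa*\Psi(U)$. Then $|\zeta|\le C\theta L$ and

$$\int\nabla\zeta:d\mathcal S=\sum_{\alpha=1}^d\int\Psi'(U_\alpha)|\nabla U_\alpha|^2 .$$

Use (4.2) with $\xi_i=\zeta(X_i)$. The dependence of $\zeta$ on the configuration changes the total divergence by at most $C\ell^{1-d}\sum_in_i$. Hence

$$\sum_\alpha\mathbb E\,\Psi'(U_\alpha)|\nabla U_\alpha|^2\le C(\ell^{1-d}+\theta).$$

Since $\Psi'(U_\alpha)\to1$ in probability and $\theta$ is arbitrary, $\nabla U\approx0$.

Write $\mathcal S*\kappa=\pi\,\mathrm{Id}+E$ with $E$ traceless. By Lemma 4.4 and Proposition 4.3, $\mathbb E|E|\to0$ in the iterated limit. We have $\operatorname{div}U=\pi+\Delta^{-1}\operatorname{div}\operatorname{div}E$. The last operator is of weak type $(1,1)$, with a constant independent of $L$. Thus $\pi\approx0$, as required.

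Now let $d=1$ and $\eta>0$. By Lemma 4.4 and Proposition 4.3, there is a smooth bounded Lipschitz function $\Pi$ such that $D=\Pi(\vartheta*\rho_\ell)*(\delta_0-k_{\ell'})$ satisfies $\mathbb E|\mathcal S*\kappa-D|\le\eta$ in the iterated limit. Take $\zeta=\Gamma'*\tanh D$. By (4.5), $|\zeta|=o(L)$ and $|\partial\zeta/\partial X_i|\le C\|\Pi'\|_\infty/\ell$. Then (4.2) gives $\mathbb E[(\mathcal S*\kappa)\tanh D]\le C_\eta/\ell+o(1)$. It follows that $\mathbb E[D\tanh D]\le\eta$ in the limit. Since $\eta$ is arbitrary, $\mathcal S*\kappa\approx0$. □

**Proposition 4.6.** *For any mesoscopic $\ell'$ and $\ell''$, $S_{\ell'}-P(\rho_{\ell''})\mathrm{Id}\to0$ in probability.*

**Proof.** By Lemmas 4.4 and 4.5, $S_m\approx P(\rho_\ell)\mathrm{Id}$ for every mesoscopic $m$. It remains to show that $P(\rho_{\ell''})\approx P(\rho_\ell)$.

Let $Y'$ be uniform in the cube of side $\ell''$ centered at $Y$. For $m=\sqrt{\ell''L}$ we have $\mathbb E|S_m(Y)-S_m(Y')|\to0$. Hence $P(\rho_\ell(Y'))\approx P(\rho_\ell(Y))$.

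For $\eta>0$ the set $\mathsf J=\{r\ge0:|P(r)-P(\rho_\ell(Y))|\le\eta\}$ is an interval containing $\rho_\ell(Y)$. As $\rho_\ell$ is bounded in $L^2$, $\mathbb E\operatorname{dist}(\rho_\ell(Y'),\mathsf J)\to0$ in the iterated limit. By Jensen's inequality the same holds with $\rho_\ell*k_{\ell''}(Y)$ in place of $\rho_\ell(Y')$. This average differs from $\rho_{\ell''}(Y)$ by $O(\ell/\ell'')$ in mean. The conclusion follows because $P$ is uniformly continuous on bounded sets. □

We return to the controlled process. Relabel its particles by an independent uniform permutation, which does not change $(\bar\mu^N,\bar W^N,G^N)$. Let $f_t$ be the law of $\bar X(t)=L\bar x(t)$, and put $t_0=L^{-2}$.

**Lemma 4.7.** *If $\mathbb E\,\mathcal C(u)\le\bar c$, then*

$$\sup_{t\le T}\mathbb EH(\bar X(t))+\operatorname{Ent}(f_{t_0}\|\nu)+L^2\int_{t_0}^T\mathcal J(f_t)\,dt\le C(1+\bar c)N.\tag{4.6}$$

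**Proof.** The drift of $H(\bar X)$ is $-L^2|F|^2-LF\cdot u+L^2\Delta H$, and $\Delta H\le C(N+H)$. Gronwall's lemma gives

$$\sup_{t\le t_0}\mathbb EH+L^2\,\mathbb E\int_0^{t_0}|F|^2dt\le C(1+\bar c)N.\tag{4.7}$$

Let $q$ be the density at time $t_0$ of the relabeled system with neither interaction nor control. Girsanov's theorem and (4.7) give $\operatorname{Ent}(f_{t_0}\|q)\le C(1+\bar c)N$. If $\mathsf g$ is the heat kernel of $\mathbb T_L$ at time one, then

$$q(X)\le\frac1{N!}\prod_i\sum_j\mathsf g(X_i-X_j(0)).$$

By the Gaussian decay of $\mathsf g$ and (2.1),

$$\log(N^Nq(X))\le N+\sum_{i,j}\mathsf g(X_i-X_j(0))\le C(N+H(X)).$$

The normalizing constant of $\nu$ lies between $N^Ne^{-CN}$ and $N^N$. This proves the bound on $\operatorname{Ent}(f_{t_0}\|\nu)$. It also shows that $\mathbb EH(\bar X(t))\le\operatorname{Ent}(f_t\|\nu)+CN$.

The laws $f_t$ solve a Fokker–Planck equation in which $u$ is replaced by its bounded conditional expectation given $\bar X(t)$. The entropy production inequality for this equation is

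$$\operatorname{Ent}(f_t\|\nu)+\frac{L^2}2\int_{t_0}^t\mathcal J(f_{t'})\,dt'\le\operatorname{Ent}(f_{t_0}\|\nu)+2N\,\mathbb E\,\mathcal C(u),\tag{4.8}$$

and (4.6) follows. □

**Proof of Theorem 3.3.** Let $\mathcal S^N_t$ be $N^{-1}$ times the image of the stress of $\bar X(t)$ under $y\mapsto y/L$. By (2.3),

$$\bar W^N_t=-\int_0^t\operatorname{div}\mathcal S^N_{t'}\,dt'+G^N_t+\mathcal M^N_t,\tag{4.9}$$

where $\mathcal M^N$ is a martingale with $\mathbb E\sup_t\|\mathcal M^N_t\|_{\mathbb H}^2\le C/N$.

Fisher information is convex, so by (4.6) the average of $f_t$ over $[t_0,T]$ satisfies (4.1). The interval $[0,t_0]$ contributes $O(t_0)$ in mean to the stress term. By Proposition 4.3, the masses $|\mathcal S^N_t|(\mathbb T)$ are uniformly integrable on $\Omega\times[0,T]$. Thus the stress term is bounded and equicontinuous in $H^{-d-1}$, in probability. The same holds for $G^N$ by the Cauchy–Schwarz inequality. Since $H^{-d-1}$ embeds compactly in $\mathbb H$ and $\bar\mu^N_t=\mu^N_0-\operatorname{div}\bar W^N_t$, tightness follows.

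Take an almost sure realization of a convergent subsequence. The stress is a function of $\bar\mu^N$, so it remains defined. By (2.1), (4.6) and Fatou's lemma, $\mu$ has a density with $\mathbb E\int_Q\rho^2\le C(1+\bar c)$.

Proposition 4.6 implies that

$$\mathcal S^N*k_{\delta_N}-P(\bar\mu^N*k_\delta)\mathrm{Id}\to0$$

in measure on $\Omega\times Q$, as $N\to\infty$ and then $\delta\to0$. Otherwise a diagonal choice would produce a mesoscopic sequence violating that proposition. In the same limit $\bar\mu^N*k_\delta\to\rho$ in measure. Therefore $\mathcal S^N*k_{\delta_N}\to P(\rho)\mathrm{Id}$ in measure, and in $L^1$ by Proposition 4.3. Another use of Proposition 4.6 gives $P(\bar\mu^N*k_{\delta_N})\to P(\rho)$ in measure. Passing to the limit in (4.9), we find $W_t=G_t-\int_0^t\nabla P(\rho)\,dt'$.

For smooth vector fields $\xi$ on $Q$,

$$2\langle\partial_tG^N,\xi\rangle-\int_0^T\!\!\int|\xi|^2d\bar\mu^N_t\,dt\le4\,\mathcal C(u^N).$$

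The supremum over $\xi$ of the left side is lower semicontinuous in $(\bar\mu^N,G^N)$. Fatou's lemma and the Riesz representation theorem give $\partial_tG=\rho u$, with $\frac14\mathbb E\int_Q\rho|u|^2\le\liminf\mathbb E\,\mathcal C(u^N)$.

It remains to bound $\mathcal D(\rho)$. Put

$$w_\xi(t,X)=N\Big(\int\nabla\xi(t):d\mathcal S^N-\int|\xi(t)|^2d\mu^N\Big).$$

By (2.3) and (4.2), the mean of $w_\xi(t,\cdot)$ under any law $h\nu$ is at most $L^2\mathcal J/4$. This is the Dirichlet form of $\sqrt h$ for (1.1). The Feynman–Kac bound ([15], Appendix 1, Section 7) therefore gives $\mathbb E\exp\int_{t_0}^Tw_\xi\,dt\le1$ for the stationary process.

On $[t_0,T]$ the relabeled controlled process has entropy at most $\operatorname{Ent}(f_{t_0}\|\nu)+N\bar c$ relative to the stationary one. For fields $\xi_1=0,\xi_2,\dots,\xi_m$, the entropy inequality yields

$$\mathbb E\max_{k\le m}\int_{t_0}^Tw_{\xi_k}(t,\bar X(t))\,dt\le C(1+\bar c)N+\log m .$$

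Divide by $N$ and let $N\to\infty$. Then let the $\xi_k$ exhaust a set dense in $C^1$. We obtain

$$\mathbb E\sup_\xi\int_Q\big(P(\rho)\operatorname{div}\xi-\rho|\xi|^2\big)\le C(1+\bar c).$$

By the Riesz theorem, $\nabla P(\rho)\in L^1(Q)$ a.s. and the supremum equals $\mathcal D(\rho)/4$. □

## 5. Proof of Theorem 3.4

In this section the only properties of $P$ that we use are continuity, monotonicity and (2.2). Equations may contain a finite signed measure $m$ on $Q$ as a source. The statement $\partial_tz+\operatorname{div}j=m$, $z(0)=z_0$, means that

$$\int_Q(z\,\partial_t\varphi+j\cdot\nabla\varphi)+\int\varphi\,dm+\int_{\mathbb T}z_0\,\varphi(0)=0$$

for all smooth $\varphi$ vanishing at time $T$. Laplacians are likewise moved onto $\varphi$.

The first lemma removes the high densities.

**Lemma 5.1.** *Let $(\mu,W)$ be admissible, with density $\rho$ and control $u$. For every $k\ge1$ there is an $M$ with $P(M)\in[k,2k]$ such that*

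$$\partial_t(\rho\wedge M)=\Delta P(\rho\wedge M)-\operatorname{div}(\rho u1_{\{\rho<M\}})+m,$$

*with initial value $\rho_0\wedge M$, where*

$$\|m\|+\|\rho_0-\rho_0\wedge M\|_1\le Ck^{-1/2}\big(1+\mathcal D(\rho)+I(\mu,W)\big).$$

**Proof.** Put $p=P(\rho)$, $j=\rho u-\nabla p$ and $w=p\wedge\sqrt p$. By (2.2), $c\rho\le w\le C\rho$ and $|\nabla w|^2\le C|\nabla p|^2/\rho$. Thus $w\in L^2([0,T]:H^1)$, although $\rho$ need not have a gradient.

For $t<0$ set $\rho=\rho_0$, $j=0$ and $w=0$. A superscript $h$ denotes convolution with the time kernel $h^{-1}e^{-t/h}1_{\{t>0\}}$ of [18] and with a spatial mollifier. Choose the spatial scale so small that mollification changes $\rho$ by $o(h)$ in $L^1(Q)$. Then

$$-\operatorname{div}j^h=\partial_t\rho^h=(\rho-\rho^h)/h+o(1)\quad\text{in }L^1(Q).$$

Choose $c_1\in(0,1]$ so that $c_1w^h\le P(\rho^h)$ for all $h$, and put $\pi_h=p\vee c_1w^h$. For $k_*\in[k,2k]$ and $\eta>0$, take a smooth nonincreasing $\zeta$ equal to one below $k_*$ and to zero above $k_*+\eta$, with $|\zeta'|\le2/\eta$. With $\Theta(r)=\int_0^r\zeta(P(r'))\,dr'$,

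$$\partial_t\Theta(\rho^h)+\operatorname{div}\big(\zeta(\pi_h)j^h\big)=\Xi_h+j^h\cdot\nabla\zeta(\pi_h)+o(1),\tag{5.1}$$

where

$$\Xi_h=\big[\zeta(P(\rho^h))-\zeta(\pi_h)\big](\rho-\rho^h)/h .$$

If $\rho>\rho^h$ then $\pi_h\ge P(\rho^h)$, and if $\rho<\rho^h$ then $\pi_h\le P(\rho^h)$. Hence $\Xi_h\ge0$.

The function $\zeta(\pi_h)=\zeta(p)\wedge\zeta(c_1w^h)$ converges to $\zeta(p)$ in $L^2([0,T]:H^1)$. Its gradient vanishes a.e. outside $\{c_1w^h<k_*+\eta\}$. On that set $|j^h|^2\le w^h\,(|j|^2/w)^h$ is uniformly integrable. So $j^h\cdot\nabla\zeta(\pi_h)\to j\cdot\nabla\zeta(p)$ in $L^1(Q)$.

Integrating (5.1) over $Q$ bounds the mass of $\Xi_h$, because $\int\Theta(\rho^h(T))\le1$. Letting $h\to0$, we obtain $\partial_t\Theta(\rho)+\operatorname{div}(\zeta(p)j)=m_\eta$, with initial value $\Theta(\rho_0)$ and

$$\|m_\eta\|\le\int_{\mathbb T}(\rho_0-\Theta(\rho_0))+2\int_Q|\zeta'(p)|\,|j|\,|\nabla p|.$$

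Since $\rho\le C\sqrt k$ on $\{p\le2k\}$, the image of $|j||\nabla p|\,dx\,dt$ under $p$ gives mass at most $C\sqrt k(\mathcal D+I)$ to $[k,2k]$. Its derivative is therefore at most $Ck^{-1/2}(\mathcal D+I)$ on a subset of positive measure. Choose $k_*$ in this subset so that $P^{-1}(k_*)$ is a single point $M$ and $\{p=k_*\}$ is null. Only countably many levels are excluded.

Now let $\eta\to0$. The initial terms are bounded by $\int(\rho_0-M)_+\le\|\rho_0\|_2^2/M\le Ck^{-1/2}$. □

The next estimate is proved by the duality method for degenerate diffusions (cf. [26], Chapter 6). What matters is that the coefficient of $\|m\|$ does not depend on $B$ or $v$.

**Lemma 5.2.** *Let $v$ be a smooth vector field on $Q$ and $\gamma\in(0,1]$. Suppose that*

$$\partial_tz=\Delta(q+y)-\operatorname{div}(zv+e)+m,\qquad z(0)=z_0,$$

*where $zq\ge0$, $|z|\vee|q|\le B$, $|e|\le B(|z|\wedge|q|)$ and $|y|\le\gamma$. Then for smooth $\psi$,*

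$$\Big|\int_Qz\psi\Big|\le T\|\psi\|_\infty\big(\|z_0\|_1+\|m\|\big)+C_{B,v,\psi}\sqrt\gamma .$$

**Proof.** Put $a=(|q|+\gamma)/(|z|+\gamma)$ and $b=e/z$, with $b=0$ where $z=0$. Direct computation gives

$$a\ge\frac\gamma{B+\gamma},\qquad\frac{(q-az)^2}a\le B\gamma,\qquad|b|^2\le B^2a.$$

Extend $a$ by one and $b$ by zero outside $Q$, and let $\tilde a,\tilde b$ be their convolutions with the same mollifier. By Jensen's inequality $|\tilde b|^2\le B^2\tilde a$. Solve

$$\partial_t\varphi+\tilde a\Delta\varphi+(v+\tilde b)\cdot\nabla\varphi=-\psi,\qquad\varphi(T)=0.$$

The maximum principle gives $|\varphi|\le T\|\psi\|_\infty$. Integration by parts gives

$$\Big|\int_{\mathbb T}\Delta\varphi\;v\cdot\nabla\varphi\Big|\le C\|\nabla v\|_\infty\|\nabla\varphi\|_2^2.\tag{5.2}$$

Multiply the equation by $\Delta\varphi$ and apply (5.2) and Gronwall's lemma. This yields

$$\sup_t\|\nabla\varphi\|_2^2+\int_Q\tilde a(\Delta\varphi)^2\le C_{B,v,\psi}.$$

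Using $\varphi$ as a test function,

$$\int_Qz\psi=\int_Q\big[(q-\tilde az+y)\Delta\varphi+z(b-\tilde b)\cdot\nabla\varphi\big]+\int\varphi\,dm+\int_{\mathbb T} z_0\varphi(0).$$

Apply the Cauchy–Schwarz inequality to the first integral and remove the mollification. In the limit it is bounded by a constant times $\big(\int_Q[(q-az)^2+y^2]/a\big)^{1/2}$, which is $O(\sqrt\gamma)$. □

We now construct the path that the particles will track.

**Proposition 5.3.** *Let $(\mu,W)$ be admissible, with density $\rho$ and control $u$. Let $v$ be a smooth vector field, $\mathcal T$ a finite set of smooth functions on $Q$, and $\eta>0$. There is a $B<\infty$ such that, for every $\gamma\in(0,1]$, one can find a solution of*

$$\partial_t\rho^*=\Delta\big(P(\rho^*)+y\big)-\operatorname{div}(\rho^*v+r^*)+m^*,\qquad\rho^*(0)=\rho_0^*,\tag{5.3}$$

*with $1/B\le\rho^*\le B$, $|r^*|\le B$, $|y|\le\gamma$, and*

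$$\|m^*\|+\|\rho^*_0-\rho_0\|_1+\max_{\psi\in\mathcal T}\Big|\int_Q(\rho^*-\rho)\psi\Big|\le\eta,\qquad\int_Q\frac{|r^*|^2}{\rho^*}\le C\int_Q\rho|u-v|^2+\eta .$$

**Proof.** *Step 1: truncation from above.* Apply Lemma 5.1, and put $\tilde\rho=\rho\wedge M$ and $\tilde p=P(\tilde\rho)$. Then

$$\partial_t\tilde\rho=\Delta\tilde p-\operatorname{div}(\tilde\rho v+r)+m,\qquad r=\rho(u-v)1_{\{\rho<M\}}-Mv1_{\{\rho\ge M\}}.$$

Here $r\in L^2(Q)$. As $k\to\infty$, the quantities $\|m\|$, $\|\rho-\tilde\rho\|_1$ and $\|\rho_0-\rho_0\wedge M\|_1$ vanish, and $\int_Q|r|^2/\tilde\rho\le\int_Q\rho|u-v|^2+o(1)$. Fix $k$ large.

*Step 2: smoothing the flux.* For $t<0$, extend $\tilde\rho$ by its initial value, and extend $\tilde p$, $\tilde\rho v$, $r$ and $m$ by zero. Convolve with a space–time mollifier of width $1/n$ supported in positive times. We get smooth functions satisfying

$$\partial_t\rho^n=\Delta p^n-\operatorname{div}(g^n+r^n)+m^n,\qquad 0\le\rho^n\le M,\qquad\|m^n\|_1\le\|m\|,$$

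and $(\rho^n,p^n,g^n,r^n)\to(\tilde\rho,\tilde p,\tilde\rho v,r)$ in $L^2(Q)$.

Set $P(s)=s$ for $s<0$. Choose a smooth $P_\gamma$ with $P_\gamma'>0$ and $|P_\gamma-P|\le\gamma$ on $\mathbb R$, and solve

$$\partial_t\sigma=\Delta P_\gamma(\sigma)-\operatorname{div}(\sigma v+r^n)+m^n,\qquad\sigma(0)=\rho^n(0).\tag{5.4}$$

The maximum principle gives $|\sigma|\le B_n$, with $B_n$ independent of $\gamma$. On this range the equation is uniformly parabolic, so a classical solution exists [17].

Put $z=\sigma-\rho^n$ and $q=P(\sigma)-P(\rho^n)$. Then

$$\partial_tz=\Delta(q+y_1)-\operatorname{div}(zv+y_2),\qquad z(0)=0,$$

where $y_1=P_\gamma(\sigma)-P(\sigma)+P(\rho^n)-p^n$ and $y_2=\rho^nv-g^n$. Both tend to zero in $L^2(Q)$ as $(n,\gamma)\to(\infty,0)$. By (2.2), $z^2\le C_M(1+zq)$. Test with $(-\Delta)^{-1}z$ and use (5.2) and Gronwall's lemma to get

$$\sup_t\|z\|_{H^{-1}}^2+\int_Qzq\le C_{M,v}\Big[\|y_2\|_2^2+\|y_1\|_2\Big(1+\int_Qzq\Big)^{1/2}\Big].$$

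The left side therefore tends to zero. Since $P$ is continuous and $\rho^n$ is bounded, $q\to0$ in measure. Also $\sigma_-^2\le zq$. Writing $\hat p=P_\gamma(\sigma)$, we have shown that

$$\sigma\to\tilde\rho\ \text{ in distributions},\qquad\hat p\to\tilde p\ \text{ in measure},\qquad\sigma_-\to0\ \text{ in }L^2(Q).\tag{5.5}$$

*Step 3: truncation from below.* Fix $\epsilon\in(0,1)$ and let $\gamma\le\epsilon/2$. Put

$$\Lambda=\epsilon^{-1}\int_Q|r^n|^21_{\{\epsilon\le\hat p\le2\epsilon\}}.$$

Choose $k_*\in(\epsilon,2\epsilon)$ at which the image of $|r^n|^2dx\,dt$ under $\hat p$ has derivative at most $2\Lambda$. The number $\kappa=P_\gamma^{-1}(k_*)$ lies in $[c\epsilon,C\epsilon]$.

Let $\zeta$ increase smoothly from zero to one on $[k_*,k_*+\tau]$, with $\zeta'\le2/\tau$, and be constant elsewhere. Put $\Theta(s)=\kappa+\int_\kappa^s\zeta(P_\gamma(s'))\,ds'$. Multiplying (5.4) by $\zeta(\hat p)$ gives

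$$\partial_t\Theta(\sigma)=\operatorname{div}\big(\zeta(\hat p)(\nabla\hat p-r^n)-\Theta(\sigma)v\big)+m_\tau,$$

where

$$m_\tau=\zeta'(\hat p)\big(r^n\cdot\nabla\hat p-|\nabla\hat p|^2\big)+\zeta(\hat p)m^n+\big(\Theta(\sigma)-\sigma\Theta'(\sigma)\big)\operatorname{div}v .$$

The first term is at most $\zeta'(\hat p)|r^n|^2/4$, and $|\Theta(s)-s\Theta'(s)|\le\kappa$ for small $\tau$. This bounds the positive part of $m_\tau$. The negative part is then bounded by the mass balance

$$\int_Qm_\tau=\int_{\mathbb T}\big[\Theta(\sigma(T))-\Theta(\sigma(0))\big]\ge-\|m\|-\kappa-o(1),\qquad\tau\to0.$$

Letting $\tau\to0$, we obtain (5.3) with

$$\rho^*=\sigma\vee\kappa,\qquad r^*=r^n1_{\{\sigma>\kappa\}},\qquad y=P_\gamma(\rho^*)-P(\rho^*),$$

and with $\|m^*\|\le3\|m\|+C_v\epsilon+C\Lambda$.

On $\{\sigma>\kappa\}$ we have $\hat p\ge\epsilon$ and $\sigma\ge c(\hat p\wedge\sqrt{\hat p})$. By (5.5) and the convergence of $r^n$ in $L^2$, as $(n,\gamma)\to(\infty,0)$,

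$$\limsup\int_Q\frac{|r^*|^2}{\rho^*}\le C\int_Q\frac{|r|^2}{\tilde\rho},\qquad\limsup\Lambda\le C\int_Q\frac{|r|^2}{\tilde\rho}1_{\{0<\tilde p\le2\epsilon\}}.$$

The last integral vanishes as $\epsilon\to0$. Finally $0\le\rho^*-\sigma\le\kappa+\sigma_-$, and $\rho^n(0)\to\rho_0\wedge M$ in $L^1$.

Choose $\epsilon$ small and then $n$ large. All the assertions hold for every sufficiently small $\gamma$, with $B$ depending on $\epsilon$ and $n$ but not on $\gamma$. They then hold for larger $\gamma$ as well. □

**Proof of Theorem 3.4.** Let $\rho$ and $u$ be the density and control of $(\mu,W)$. Fix $\eta\in(0,1)$, a finite set $\mathcal T$ of smooth functions and a finite set $\mathcal V$ of smooth vector fields on $Q$. Choose a smooth $v$ with $\int_Q\rho|u-v|^2\le\eta$. Add $|v|^2$ and the functions $v\cdot\xi$, $\xi\in\mathcal V$, to $\mathcal T$. Apply Proposition 5.3 with $\eta/(1+\max_{\mathcal T}\|\psi\|_\infty)$ in place of $\eta$. The parameter $\gamma$ will be chosen last.

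By (2.2) there is a $c_2\in(0,1/2)$ such that $r\le c_2r'$ implies $P(r)\le P(r')/2$. Define a feedback control by

$$\varrho^N=\bar\mu^N*k_{\delta_N},\qquad h^N=\frac{r^*}{\varrho^N\vee c_2^2\rho^*},\qquad u_i^N=\big(v+k_{\delta_N}*h^N\big)(t,\bar x_i).$$

For each $N$ it is bounded and Lipschitz in the positions, so it defines an element of $\mathcal A_N$. By Jensen's inequality,

$$\frac1N\sum_i\int_0^T|u^N_i-v(t,\bar x_i)|^2dt\le\int_Q|h^N|^2\varrho^N\le c_2^{-2}\int_Q\frac{|r^*|^2}{\rho^*}\le C\eta .\tag{5.6}$$

In particular, the costs are bounded by a constant $\bar c$ independent of $\gamma$.

Put $\theta^N=1\wedge\big(\varrho^N/(c_2^2\rho^*)\big)$. For smooth $\xi$,

$$\langle\partial_tG^N,\xi\rangle=\int_0^T\!\!\int v\cdot\xi\,d\bar\mu^N_t\,dt+\int_Q\theta^Nr^*\cdot\xi+O(\delta_N).$$

Consider a limit point of $(\bar\mu^N,\bar W^N,G^N,\theta^N)$, with the weak-$*$ topology on the last component, and realize the convergence almost surely. By Theorem 3.3 the limit path is admissible. Its density $\bar\rho$ and control $\bar u$ satisfy $\bar\rho\bar u=\bar\rho v+\theta r^*$, where $0\le\theta\le1$.

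On $\{\bar\rho>c_2\rho^*\}$, the inequality $\theta^N<1$ forces $P(\varrho^N)\le P(\bar\rho)/2$. Since $P(\varrho^N)\to P(\bar\rho)$ in measure,

$$\theta=1\quad\text{a.e. on }\{\bar\rho>c_2\rho^*\}.\tag{5.7}$$

Apply Lemma 5.1 to the limit path, with $k>P(B+1)+1$. Put $z=\bar\rho\wedge M-\rho^*$ and $q=P(\bar\rho\wedge M)-P(\rho^*)$. Subtracting (5.3) gives

$$\partial_tz=\Delta(q-y)-\operatorname{div}(zv+e)+m-m^*,\qquad e=\big(\theta1_{\{\bar\rho<M\}}-1\big)r^*-Mv1_{\{\bar\rho\ge M\}}.$$

By (5.7), $e$ vanishes outside $\{\bar\rho\le c_2\rho^*\}\cup\{\bar\rho\ge M\}$. On the first set $|z|\ge1/(2B)$ and $|q|\ge P(1/B)/2$. On the second, $|z|\ge1$ and $|q|\ge1$. Thus Lemma 5.2 applies, with a constant that depends only on $B$, $k$ and $v$.

Combine it with Lemma 5.1, Proposition 5.3, the bound $(\bar\rho-M)_+\le Ck^{-1/2}\bar\rho^2$, and (3.1). For $\psi\in\mathcal T$ we obtain

$$\mathbb E\Big|\int_Q(\bar\rho-\rho)\psi\Big|\le C\eta+C\|\psi\|_\infty(1+\bar c)k^{-1/2}+C_{B,k,v,\psi}\sqrt\gamma .$$

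The constants do not depend on $\gamma$ or on the limit point. Choosing $k$ large and then $\gamma$ small gives

$$\limsup_N\mathbb E\Big|\int_0^T\!\!\int\psi\,d\bar\mu^N_t\,dt-\int_Q\rho\psi\Big|\le C\eta,\qquad\psi\in\mathcal T.$$

Use this with $\psi=v\cdot\xi$ and $\psi=|v|^2$, together with (5.6). We find

$$\limsup_N\mathbb E\Big|\langle\partial_tG^N,\xi\rangle-\int_Q\rho u\cdot\xi\Big|\le C(1+\|\xi\|_\infty)\sqrt\eta,\qquad\xi\in\mathcal V,$$

$$\limsup_N\big(\mathbb E\,\mathcal C(u^N)\big)^{1/2}\le I(\mu,W)^{1/2}+C\sqrt\eta .$$

Now let $\eta\to0$, let $\mathcal T$ and $\mathcal V$ increase to countable dense sets, and choose the controls diagonally. The resulting sequence has $\limsup_N\mathbb E\,\mathcal C(u^N)\le I(\mu,W)$. By Theorem 3.3 it is tight and each limit point is admissible. The estimates above show that the limit has density $\rho$ and control flux $\rho u$. It therefore equals $(\mu,W)$, and the convergence holds in probability. □

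## Notational conventions

- The constants $c$ and $C$ are positive and depend only on $d$, $V$, $T$ and $C_0$, unless further dependence is stated or shown by subscripts.
- $\mathcal P(\mathbb T)$ is the space of probability measures with the weak topology, and $\operatorname{Ent}(\cdot\|\cdot)$ is relative entropy.
- $\|m\|$ is the total variation of a measure, and $A:B=\sum_{\alpha,\beta}A_{\alpha\beta}B_{\alpha\beta}$.
- In quotients such as $|j|^2/\rho$ we set $0/0=0$ and $a/0=\infty$ for $a>0$.
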